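\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ECC}{\textsc{Edge Clique Cover}}
\newcommand{\ecc}{\operatorname{ecc}}
\newcommand{\brk}{\operatorname{rank}_{\mathbb B}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathop{\mathbb E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}

\title{\ECC{} is double-exponentially hard even to approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the edges of a graph can be covered with $k$ cliques. Such a cover can be found in time double-exponential in $k$, and a cover with $4^k$ cliques can be found in polynomial time. Cygan, Pilipczuk and Pilipczuk proved that the first running time is essentially necessary for exact solutions. We show that it remains so under very generous approximation. For every $g\ge 2$ we reduce a 3-CNF formula of size $n$, in time $n^{\mathrm{polylog}\,g}$, to the problem of distinguishing graphs coverable with $k=\mathrm{polylog}(g)\cdot\log n$ cliques from graphs that need more than $gk$ cliques. Consequently, unless 3-CNF-SAT is solvable in time $2^{n^{o(1)}}$, every constant-factor approximation needs time $2^{2^{\Omega(k)}}$, and for every $\delta>0$ there is $\varepsilon>0$ such that ratio $2^{k^\varepsilon}$ needs time $2^{2^{k^{1-\delta}}}$. The same holds for Boolean rank. In particular, it is quasi-NP-hard to distinguish total functions of nondeterministic communication complexity $c$ from those of complexity $2^{\Omega(c)}$, which is optimal up to the constant in the exponent.
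\end{abstract}

\section{Introduction}

Lower bounds on the running time of parameterized algorithms usually concern exact answers. When such a bound is prohibitive, the next question is whether it can be avoided by settling for an approximation. We answer this question for the standard example of a problem with double-exponential complexity.

\medskip
\noindent\fbox{\begin{minipage}{0.95\textwidth}
\ECC\\
\textbf{Input:} A graph $G$ and an integer $k$.\\
\textbf{Question:} Is $\ecc(G)\le k$, where $\ecc(G)$ is the least number of cliques of $G$ that cover all its edges?
\end{minipage}}
\medskip

The bipartite counterpart of $\ecc(G)$ is the biclique cover number, or \emph{Boolean rank} $\brk(M)$ of a $0/1$ matrix $M$. It is the least number of all-one submatrices that cover the ones of $M$. Its logarithm, rounded up, is the nondeterministic communication complexity of $M$; see \cite{parnas} for a survey.

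The reduction rules of Gramm et al.~\cite{gramm} leave at most $2^k$ vertices in a yes-instance. Exhaustive search then solves the problem in time $2^{2^{O(k)}}|V(G)|^{O(1)}$, while covering every remaining edge separately gives a cover with at most $4^k$ cliques in polynomial time. Cygan, Pilipczuk and Pilipczuk~\cite{cpp} explained why the first algorithm has not been improved: 3-CNF-SAT reduces in polynomial time to instances with $k=O(\log n)$. Chandran, Issac and Karrenbauer~\cite{cik} proved the same for Boolean rank. These are lower bounds for the exact problem; one extra clique covers the no-instances of \cite{cpp}.

On the approximation side, hardness within a polynomial factor goes back to Simon~\cite{simon} and Lund and Yannakakis~\cite{ly}, and Chalermsook et al.~\cite{chhk} obtained nearly tight ratios for Boolean rank in terms of the size $N$ of the matrix. In these results the optimum is at least $2^{(\log N)^{\Omega(1)}}$. Hence they give no double-exponential bound, and the gap is at most quasipolynomial in the optimum. To our knowledge, it was open whether ratio $2$ is achievable in single-exponential time, and whether ratio $2^{\mathrm{polylog}\,k}$ is achievable in polynomial time.

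Our main result rules out both, and much more.

\begin{theorem}\label{thm:main}
There are a constant $C\ge1$ and a deterministic algorithm that, given a 3-CNF formula $\Phi$ of size $n\ge2$ and an integer $g\ge2$, constructs in time $n^{O(\log^C g)}$ a graph $G$ and an integer $k=O(\log^C g\cdot\log n)$ such that
\begin{itemize}
\item if $\Phi$ is satisfiable, then $\ecc(G)\le k$;
\item if $\Phi$ is unsatisfiable, then $\ecc(G)>gk$.
\end{itemize}
The same holds with a matrix $M$ and $\brk(M)$ in place of $G$ and $\ecc(G)$.
\end{theorem}

For constant $g$ this is a polynomial-time reduction with $k=O(\log n)$, as in \cite{cpp}, but with an arbitrary constant gap. For larger $g$ the parameter grows only polylogarithmically with the gap.

We say that an algorithm \emph{has ratio} $g(k)$ if it distinguishes $\ecc(G)\le k$ from $\ecc(G)>g(k)\cdot k$. Lower bounds for this task also apply to finding covers.

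\begin{corollary}\label{cor:qp}
There is $\varepsilon>0$ such that, unless NP is contained in quasipolynomial time, no algorithm with ratio $2^{k^\varepsilon}$ runs in time $2^{k^{O(1)}}|V(G)|^{O(1)}$.
\end{corollary}

Thus no efficient algorithm improves on the trivial $4^k$ by more than a polynomial in the exponent. Under a stronger assumption the time bound becomes double-exponential.

\begin{corollary}\label{cor:double}
Assume that 3-CNF-SAT cannot be solved in time $2^{n^{o(1)}}$.
\begin{enumerate}
\item[(a)] No algorithm with constant ratio runs in time $2^{2^{o(k)}}|V(G)|^{O(1)}$.
\item[(b)] For every $\delta\in(0,1)$ there is $\varepsilon>0$ such that no algorithm with ratio $2^{k^\varepsilon}$ runs in time $2^{2^{k^{1-\delta}}}|V(G)|^{O(1)}$.
\end{enumerate}
\end{corollary}

This assumption is much weaker than the Exponential Time Hypothesis, which a recent preprint claims to refute \cite{eth-false}. An algorithm running in time $2^{o(n)}$ does not by itself contradict it. Both corollaries hold for Boolean rank as well, and we obtain the following.

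\begin{corollary}\label{cor:cc}
There is $\varepsilon>0$ such that, unless NP is contained in quasipolynomial time, no polynomial-time algorithm, given a $0/1$ matrix and an integer $c$, distinguishes nondeterministic communication complexity at most $c$ from complexity greater than $2^{\varepsilon c}$.
\end{corollary}

This is optimal up to the value of $\varepsilon$. Indeed, the number $r$ of distinct nonzero rows satisfies $\brk(M)\le r\le 2^{\brk(M)}$, so counting rows distinguishes $c$ from more than $2^c$.

\begin{proof}[Proof of Corollaries \ref{cor:qp}--\ref{cor:cc}]
For Corollaries \ref{cor:qp} and \ref{cor:cc} take $g=n$ and $\varepsilon=1/(C+2)$. The reduction runs in quasipolynomial time, and $(2k)^\varepsilon\le\log n$ for large $n$. In Corollary \ref{cor:cc} put $c=\lceil\log k\rceil$. For Corollary \ref{cor:double}(a) take $g$ constant, so that $2^{2^{o(k)}}=2^{n^{o(1)}}$. For (b) take $\log g=\lceil(\log n)^{\delta/C}\rceil$ and $\varepsilon=\delta/(2C)$. Then $k=O((\log n)^{1+\delta})$, so $k^{1-\delta}=o(\log n)$, and $k^\varepsilon\le\log g$ for large $n$.
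\end{proof}

The proof of Theorem \ref{thm:main} has two independent parts. Section \ref{sec:col} produces, in time $n^{K^{O(1)}}$, a graph that is either $K^{O(1)}$-colourable or has no independent set of density above $2^{1-K}$. For constant $K$ such a gap was proved by Huang~\cite{huang}, who built on Chan~\cite{chan} and Khot~\cite{khot}, and for constant gaps even $3$-colourable graphs are now reported to be hard \cite{fmw,three-col}. What matters here is the size of the graph. The long codes in \cite{chan,huang} have length double-exponential in $K$, so the gap is only polylogarithmic in the size, and we need it to be far larger.

We keep Chan's direct sum of games, the conflict graph of Feige et al.~\cite{fglss}, and the device of appending free bits to a label so that the whole graph can be coloured \cite{fk,khot}. The code and the analysis are different. Short replacements for the long code originate in \cite{short,dg}, and Khot and Saket~\cite{ks} used products of functions as noise that suppresses characters of high rank. We apply such noise to a dual BCH code. The Hankel-matrix argument from BCH decoding then shows that the surviving characters behave like those of a long code.

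Section \ref{sec:cover} turns colourings into clique covers. A colouring instance is a matrix with unspecified entries: ones on the diagonal, zeros on the edges, and nothing elsewhere. As in \cite{simon,cpp}, one would like to declare the other entries \emph{free} and cover them separately. For graphs of degree $\Delta$ the standard bound on the cost is $O(\Delta\log |V|)$ \cite{alon}, which exceeds the chromatic number and destroys our gap. Instead, we extend rows and columns by shares of a certificate that two vertices are \emph{equal or adjacent}. An invalid certificate has a local error, so all invalid ones are cheap to cover. A small part of a valid certificate does not reveal which of the two cases holds, so it does not help with the remaining entries.

Adding certificates to make a function total is the idea behind cheat sheets \cite{abk}, and locally checkable proofs that hide information appear in \cite{kpt}. Our certificate is a two-dimensional version of Kilian's randomization \cite{kilian} of Barrington's programs \cite{barrington}. We analyse rectangles with the density argument of G\"o\"os et al.~\cite{glmwz}.

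\section{An exponential gap for colouring}\label{sec:col}

Logarithms are binary and $[m]=\{1,\dots,m\}$. A \emph{rectangle} is a Cartesian product of two sets. We denote the chromatic and independence numbers of $H$ by $\chi(H)$ and $\alpha(H)$. Section \ref{sec:cover} needs the following structural property.

\begin{definition}
An \emph{$(F,\Delta)$-description} of a graph $H$ consists of a relation $\cN\subseteq V(H)^2$ whose complement is a union of at most $F$ rectangles, a \emph{name} $\eta(\omega)\in\{0,1\}^\nu$ for every vertex $\omega$, and a Boolean formula $\Psi$ of fan-in two and depth at most $\Delta$. We require that $\omega,\omega'$ are equal or adjacent if and only if $(\omega,\omega')\in\cN$ and $\Psi(\eta(\omega),\eta(\omega'))=1$.
\end{definition}

This section proves the following theorem.

\begin{theorem}\label{thm:col}
Given a 3-CNF formula $\Phi$ of size $n$ and a power of two $K\ge4$, one can construct in time $n^{K^{O(1)}}$ a graph $H$ with a $(K^{O(1)}\log n,\,O(\log K))$-description such that $\chi(H)\le2K^{65}$ if $\Phi$ is satisfiable, and $\alpha(H)\le2^{1-K}|V(H)|$ otherwise.
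\end{theorem}

We use two known results. The first combines the PCP theorem \cite{almss,as}, in Feige's form \cite{feige}, with parallel repetition \cite{raz}. In polynomial time, $\Phi$ can be transformed into a formula $\Phi'$ in which every clause has three distinct variables and every variable occurs in five clauses, with the following property. Consider the game in which $v$ is a list of $r$ independent uniform clauses of $\Phi'$ and $u$ lists a uniform variable from each of them. The first prover sees $v$ and answers $\sigma\in[7]^r$, naming a satisfying assignment of each clause. The second sees $u$ and answers $\tau\in\{0,1\}^r$. They win if $\pi_{v,u}(\sigma)=\tau$, where $\pi_{v,u}$ reads off the chosen variables. If $\Phi$ is satisfiable, then so is $\Phi'$, and the provers can always win. Otherwise they win with probability at most $2^{-c_0r}$, for an absolute constant $c_0>0$.

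The second is Bonami's inequality \cite[Chapter 9]{odonnell}. For independent uniform signs $\epsilon_\alpha$, real coefficients $p_A$ and $q\ge2$,
\begin{equation}\label{eq:bonami}
\Big\|\sum_A p_A\prod_{\alpha\in A}\epsilon_\alpha\Big\|_q^2\le\sum_A(q-1)^{|A|}p_A^2 .
\end{equation}

Write $K=2^t$ and fix the parameters
\[
R=5K^2,\quad d=2KR,\quad \delta=2^{-3K},\quad B=(2K)^{KR},\quad
\kappa=2\log(B/\delta),\quad \ell=\lceil\log(2KR)/c_0\rceil .
\]
We use the game with $r=\kappa\ell$ and split the answers into $\kappa$ \emph{blocks}. Thus $\sigma\in\Sigma^\kappa$ and $\tau\in\Gamma^\kappa$, where $\Sigma=[7]^\ell$ and $\Gamma=\{0,1\}^\ell$. Note that $R$, $d$, $\kappa$ and $|\Sigma|$ are $K^{O(1)}$.

All function spaces below are $\F_2$-spaces of $\F_2$-valued functions. The product of two such spaces is the span of the pointwise products. A real function $f$ on a space $\mathcal A$ has the Fourier expansion $f=\sum_{\lambda\in\mathcal A^*}\hat f(\lambda)\chi_\lambda$, where $\chi_\lambda(c)=(-1)^{\lambda(c)}$. Norms refer to the uniform distribution.

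\subsection{The code}

Let $\F$ be the field of dimension $\kappa|\Sigma|$ over $\F_2$, with a basis $(\beta_{b,s})_{b\in[\kappa],s\in\Sigma}$. Define $\zeta:\Sigma^\kappa\to\F$ by $\zeta(\sigma)=\sum_b\beta_{b,\sigma_b}$. Let $\cC$ be the span of the coordinates of the functions $\zeta^0,\zeta^1,\dots,\zeta^d$. It has dimension $K^{O(1)}$ and contains the constants and all indicators $\one[\sigma_b=s]$.

We extend functionals $\F$-linearly to $\F$-valued functions. A functional $\lambda\in\cC^*$ is then determined by the values $\lambda(\zeta^e)$, $0\le e\le d$. If $f=\sum f_{b,s}\beta_{b,s}$ has $\F_2$-valued coordinates $f_{b,s}\in\cC$, then $f^2=\sum f_{b,s}\beta_{b,s}^2$, and therefore
\begin{equation}\label{eq:frob}
\lambda(f^2)=\lambda(f)^2 .
\end{equation}
Put $\supp_b\lambda=\{s\in\Sigma:\lambda(\one[\sigma_b=s])=1\}$.

\begin{definition}
A functional $\lambda\in\cC^*$ is \emph{tame} if $|\supp_b\lambda|\le R$ for all $b$, and there is a set $A(\lambda)$ of at most $R$ elements of the algebraic closure $\overline\F$ such that $\lambda(\zeta^e)=\sum_{\alpha\in A(\lambda)}\alpha^e$ for all $0\le e\le d$. Here $0^0=1$.
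\end{definition}

By the Vandermonde determinant, these power sums cannot all vanish for a nonempty set of at most $d=2KR$ elements. Taking symmetric differences, we see that $A(\lambda)$ is unique, and that for tame $\lambda_1,\dots,\lambda_m$ with $m\le2K$,
\begin{equation}\label{eq:indep}
\lambda_1+\dots+\lambda_m=0\iff\text{every element lies in an even number of the sets }A(\lambda_i).
\end{equation}

The \emph{rank} of $\Lambda\in(\cC\cdot\cC)^*$ is the rank of the bilinear form $(c,c')\mapsto\Lambda(cc')$ on $\cC$.

\begin{lemma}\label{lem:tame}
If $\Lambda\in(\cC\cdot\cC)^*$ has rank $\rho\le R$, then $\lambda=\Lambda|_{\cC}$ is tame and $|A(\lambda)|\le\rho$.
\end{lemma}
\begin{proof}
On the indicators of block $b$ the form is diagonal, with $|\supp_b\lambda|$ nonzero entries. Hence $|\supp_b\lambda|\le\rho$.

Extending scalars to $\F$ preserves the rank. So there is a nonzero $p\in\F[X]$ of degree at most $\rho$ with $\Lambda(p(\zeta)\zeta^e)=0$ for all $0\le e\le d$. Define a linear functional $\vartheta$ on polynomials over $\overline\F$ of degree at most $d$ by $\vartheta(X^e)=\lambda(\zeta^e)$. It vanishes on multiples of $p$, so it factors through the algebra $\overline\F[X]/(p)$.

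Every element of this algebra has a representative of degree at most $d/2$. Thus \eqref{eq:frob} gives $\vartheta(f^2)=\vartheta(f)^2$ on the whole algebra. It follows that $\vartheta$ vanishes on nilpotents and maps idempotents to $0$ or $1$. Modulo nilpotents, $f$ equals $\sum_\alpha f(\alpha)\iota_\alpha$, where $\alpha$ ranges over the distinct roots of $p$ and $\iota_\alpha$ are the corresponding idempotents. We may therefore take $A(\lambda)=\{\alpha:\vartheta(\iota_\alpha)=1\}$.
\end{proof}

Call a real function on $\cC$ \emph{tame} if its Fourier support consists of tame functionals. By \eqref{eq:indep}, a tame function $P$ has the same $2K$-th moment as $\sum_\lambda\hat P(\lambda)\prod_{\alpha\in A(\lambda)}\epsilon_\alpha$. Hence \eqref{eq:bonami} yields
\begin{equation}\label{eq:hyper}
\|P\|_{2K}^2\le\sum_\lambda(2K)^{|A(\lambda)|}\hat P(\lambda)^2 .
\end{equation}

The next lemma shows that certain averages of tame functions have small Fourier $\ell_1$-norm. This will let a prover sample a character from them.

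\begin{lemma}\label{lem:spectral}
Let $S\subseteq\F_2^t\setminus\{0\}$, and let $P_i$, $i\in S$, be tame functions with $\|P_i\|_2\le1$. Define
\[
h(c)=\Ex_L\prod_{i\in S}P_i(c+L(i)),
\]
where $L:\F_2^t\to\cC$ is a uniform linear map. Then $\sum_\lambda|\hat h(\lambda)|\le B$. Moreover, if $\hat h(\lambda)\neq0$, then $|\supp_b\lambda|\le KR$ for all $b$.
\end{lemma}
\begin{proof}
Expand the product. A tuple $(\lambda_i)_{i\in S}$ of tame functionals contributes $\prod_i\hat P_i(\lambda_i)$ to the coefficient of $\sum_i\lambda_i$ if $\sum_{i:\,i_m=1}\lambda_i=0$ for every coordinate $m\in[t]$. Otherwise it contributes nothing. This proves the last claim. Since every $i\in S$ is nonzero, \eqref{eq:indep} shows that in a contributing tuple no element lies in exactly one of the sets $A(\lambda_i)$.

Let $X_\alpha=\epsilon_\alpha+\epsilon'_\alpha+\epsilon_\alpha\epsilon'_\alpha$, where all signs are independent and uniform. This variable equals $3$ with probability $1/4$ and $-1$ otherwise. So $\Ex X_\alpha=0$ and $\Ex X_\alpha^m\ge1$ for all $m\ge2$. Put $p_i=\sum_\lambda|\hat P_i(\lambda)|\prod_{\alpha\in A(\lambda)}X_\alpha$. By the preceding paragraph and H\"older's inequality,
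\[
\sum_\lambda|\hat h(\lambda)|\le\Ex\prod_{i\in S}p_i\le\prod_{i\in S}\|p_i\|_K .
\]
Each $p_i$ has degree at most $2R$ in the signs and satisfies $\|p_i\|_2^2\le3^R$. By \eqref{eq:bonami}, $\|p_i\|_K\le K^R3^{R/2}\le(2K)^R$.
\end{proof}

\subsection{Construction}

\subsubsection{Players and spaces}

There are $K$ \emph{players}, identified with the vectors of $\F_2^t$. Let $T=64t$. Fix sets of players $Z_1,\dots,Z_T$ such that for all $i\ne j$ there are at least $t+1$ indices $a$ with $i\in Z_a$ and $j\notin Z_a$. For uniformly random sets, Chernoff's bound shows that a given pair has at most $8t$ such indices with probability at most $e^{-2t}<K^{-2}$. So the sets exist, and exhaustive search finds them.

We consider functions of one label $\sigma_j\in\Sigma^\kappa$ for each player $j$ and of bits $y_1,\dots,y_T$. Let $\cC_j$ be the copy of $\cC$ in the argument $\sigma_j$, and put
\[
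\cD_j=\cC_j+\operatorname{span}(y_1,\dots,y_T),\qquad
\cW_i=\sum_{j,j'\neq i}\cD_j\cdot\cD_{j'} .
\]
Functions in $\cW_i$ do not depend on $\sigma_i$. Let $\cU$ be the space of functions on $\Gamma^\kappa$ spanned by the indicators $\one[\tau_b=s]$. Since $\pi_{v,u}$ acts blockwise, $\psi\circ\pi_{v,u}\in\cC$ for all $\psi\in\cU$. All these spaces have dimension $K^{O(1)}$, and bases can be computed in time $2^{K^{O(1)}}$.

\subsubsection{Vertices and edges}

A vertex $\omega$ of $H$ is a choice of the following objects:
\begin{enumerate}
\item for each player $j$, a pair $(v_j,u_j)$ of questions of the game, a function $\psi_j\in\cU$, and a linear map $L_j:\F_2^t\to\cC_j$;
\item for each ordered pair $(j,j')$ of possibly equal players, an affine map $M_{j,j'}:\F_2^t\to\cD_j\cdot\cD_{j'}$ that vanishes at $j$ and at $j'$;
\item for each $a\in[T]$ and $j\notin Z_a$, a function $x_{a,j}\in\cC_j$;
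\item for each $a\in[T]$, $i\in Z_a$ and $j\ne i$, a function $z_{a,i,j}\in\cC_j$.
\end{enumerate}
There are $n^{K^{O(1)}}$ vertices. In a uniformly random vertex these objects are independent and uniform, and each pair $(v_j,u_j)$ is distributed as in the game.

Write $\pi_j=\pi_{v_j,u_j}$, regard $\psi_j\circ\pi_j$ as an element of $\cC_j$, and put $x_a=y_a+\sum_{j\notin Z_a}x_{a,j}$. For a player $i$ define
\begin{equation}\label{eq:w}
w_i=\sum_{j\ne i}\big(\psi_j\circ\pi_j+L_j(i+j)\big)+\sum_{j,j'}M_{j,j'}(i)+\sum_{a:\,i\in Z_a}\ \sum_{j\ne i}x_a\,z_{a,i,j}.
\end{equation}
Then $w_i\in\cW_i$, because $M_{j,j'}(i)=0$ for $i\in\{j,j'\}$ and $x_a$ does not involve $\sigma_i$ for $i\in Z_a$. The \emph{query} of player $i$ is
\[
q_i(\omega)=\big((v_j)_{j\ne i},\,u_i,\,\psi_i,\,w_i\big).
\]
For a query $q$, let $\overline q$ be obtained by replacing $\psi_i$ with $\psi_i+1$. Two vertices $\omega,\omega'$ are adjacent if $q_i(\omega')=\overline{q_i(\omega)}$ for some $i$.

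The idea is as follows. Player $i$ acts as the second prover in game $i$ and as the first prover in all other games, and is asked to evaluate $\psi_i+w_i$. The maps $M_{j,j'}$ make $w_i$ uniform. The last sum in \eqref{eq:w} is noise that suppresses characters of high rank. All players share the same $O(\log K)$ multipliers $x_a$, so one of only $K^{O(1)}$ values of $y$ removes all the noise for honest players. Their answers then form an affine function of $i$.

\subsubsection{The description}

Call two clauses of $\Phi'$ \emph{close} if they share a variable. Each clause is close to at most $13$ clauses, including itself. Let $(\omega,\omega')\in\cN$ if each of the $Kr$ clauses listed in $\omega$ is close to the clause at the same position in $\omega'$. Equal or adjacent vertices satisfy this condition.

To cover the complement of $\cN$ we follow Alon~\cite{alon}. Put each clause into a set $X$ independently with probability $1/13$, and let $Y$ consist of the clauses close to no member of $X$. A given non-close pair lies in $X\times Y$ with probability at least $\frac1{13}(\frac{12}{13})^{13}$. So the non-close pairs form a union of $O(\log n)$ rectangles, and the complement of $\cN$ is a union of $O(Kr\log n)$ rectangles.

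Greedily assign one of $O(1)$ tags to each clause and each variable, so that distinct close clauses get distinct tags, and so do distinct variables that occur in close clauses. The name $\eta(\omega)$ lists $\omega$ and all the queries $q_i(\omega)$ and $\overline{q_i(\omega)}$, with clauses and variables replaced by their tags. It has $K^{O(1)}$ bits. For a pair in $\cN$, corresponding clauses or variables are equal exactly when their tags are. For such a pair, being equal or adjacent is thus a disjunction of $K+1$ equalities between substrings of the two names. This is a formula of depth $O(\log K)$.

\subsection{Completeness}

\begin{lemma}
If $\Phi$ is satisfiable, then $\chi(H)\le2K^{65}$.
\end{lemma}
\begin{proof}
Let $\sigma(v)$ and $\tau(u)$ be the answers given by a satisfying assignment of $\Phi'$. For $y\in\F_2^T$ and a query $q$ of player $i$, put
\[
\mathrm{ans}_y(q)=\psi_i(\tau(u_i))+w_i\big((\sigma(v_j))_{j\ne i},y\big).
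\]
Then $\mathrm{ans}_y(\overline q)\ne\mathrm{ans}_y(q)$.

Given $\omega$, let $\boldsymbol\sigma=(\sigma(v_j))_j$, and let $y$ be the unique vector such that all $x_a$ vanish at $(\boldsymbol\sigma,y)$. Using $\pi_j(\sigma(v_j))=\tau(u_j)$ and $L_i(0)=0$, we obtain
\[
\mathrm{ans}_y(q_i(\omega))=\sum_j\psi_j(\tau(u_j))+\sum_jL_j(i+j)(\boldsymbol\sigma)+\sum_{j,j'}M_{j,j'}(i)(\boldsymbol\sigma,y).
\]
This is an affine function of $i$. Colour $\omega$ by the pair consisting of $y$ and this function. If adjacent vertices have the same $y$, their functions differ at some $i$. The number of colours is at most $2^T\cdot2K=2K^{65}$.
\end{proof}

\subsection{Soundness}

\begin{lemma}
If $\Phi$ is unsatisfiable, then $\alpha(H)\le2^{1-K}|V(H)|$.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be an independent set. Put $f_i(q)=1$ if $q=q_i(\omega)$ for some $\omega\in\mathcal I$, put $f_i(q)=-1$ if $\overline q=q_i(\omega)$ for some $\omega\in\mathcal I$, and put $f_i(q)=0$ otherwise. This is well defined, and $f_i(\overline q)=-f_i(q)$. For a uniform vertex $\omega$,
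\[
\Pr[\omega\in\mathcal I]\le\Ex\prod_i\frac{1+f_i(q_i)}2=2^{-K}\sum_{S\subseteq\F_2^t}\Ex\prod_{i\in S}f_i(q_i).
\]
It suffices to show that for every nonempty $S$ the quantity $\Theta=\Ex\prod_{i\in S}f_i(q_i)$ satisfies $|\Theta|\le2^{-K}$.

\paragraph{Isolating one game.}
Fix $j\in S$, put $S'=S\setminus\{j\}$, and identify $\cC_j$ with $\cC$. Let $\xi$ consist of all components of $\omega$ except $(v_j,u_j)$, $\psi_j$, $L_j$ and the functions $z_{a,i,j}$ whose third index is $j$. The query $q_j$ is determined by $\xi$, $u_j$ and $\psi_j$. We write $f_j(q_j)=\phi(\psi_j)$, where the function $\phi$ on $\cU$ depends only on $(\xi,u_j)$.

For $i\in S'$, the first three entries of $q_i$ are determined by $(\xi,v_j)$, and
\[
w_i=\big(\psi_j\circ\pi_j+L_j(i+j)\big)+w_i^0+\sum_{a:\,i\in Z_a}x_az_{a,i,j},
\]
where $w_i^0\in\cW_i$ and the $x_a$ are determined by $\xi$. For $c\in\cC$, let $F_i(c)$ be the average of $f_i(q_i)$ over the functions $z_{a,i,j}$ when the bracket is replaced by $c$. The function $F_i$ depends only on $(\xi,v_j)$ and is bounded by $1$. Different players use independent functions $z_{a,i,j}$, so
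\begin{equation}\label{eq:theta}
\Theta=\Ex\big[\phi(\psi_j)\,h(\psi_j\circ\pi_j)\big],\qquad\text{where}\quad h(c)=\Ex_{L_j}\prod_{i\in S'}F_i(c+L_j(i+j)).
\end{equation}

\paragraph{The effect of the noise.}
We claim that for every $i\in S'$,
\begin{equation}\label{eq:noise}
\Ex\sum_{\lambda\text{ tame}}(2K)^{|A(\lambda)|}\hat F_i(\lambda)^2\le1,\qquad
\Ex\sum_{\lambda\text{ not tame}}\hat F_i(\lambda)^2\le2^{-R}.
\end{equation}
Condition on the first three entries of $q_i$, so that $f_i$ becomes a function $f$ on $\cW_i$. Say that $\Lambda\in\cW_i^*$ \emph{survives} if $\Lambda(x_az)=0$ for all $z\in\cC_j$ and all $a$ with $i\in Z_a$. Then
\[
\hat F_i(\lambda)=\sum_{\Lambda:\ \Lambda|_{\cC_j}=\lambda}\hat f(\Lambda)\,\chi_\Lambda(w_i^0)\,\one[\Lambda\text{ survives}].
\]
Any three distinct points of $\F_2^t$ are affinely independent. Hence $M_{j',j''}(i)$ is uniform in $\cD_{j'}\cdot\cD_{j''}$ whenever $j',j''\ne i$. So $w_i^0$ is uniform in $\cW_i$, even given everything except the maps $M_{j',j''}$. By orthogonality,
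\[
\Ex\hat F_i(\lambda)^2=\sum_{\Lambda:\ \Lambda|_{\cC_j}=\lambda}\hat f(\Lambda)^2\Pr[\Lambda\text{ survives}].
\]

Let $\rho$ be the rank of the restriction of $\Lambda$ to $\cC_j\cdot\cC_j$. Consider the indices $a$ with $i\in Z_a$ and $j\notin Z_a$; there are at least $t+1$ of them. Fix all randomness except the corresponding functions $x_{a,j}$. For each such $a$, survival requires the functional $z\mapsto\Lambda(x_{a,j}z)$ to equal a prescribed functional. These events are independent, and each has probability at most $2^{-\rho}$. Thus $\Lambda$ survives with probability at most $(2K)^{-\rho}$. By Lemma \ref{lem:tame}, $\rho\ge|A(\lambda)|$ if $\lambda$ is tame, and $\rho>R$ otherwise. Since $\sum_\Lambda\hat f(\Lambda)^2\le1$, the claim follows.

\paragraph{Truncation.}
Call $(\xi,v_j)$ \emph{good} if for all $i\in S'$ the two sums in \eqref{eq:noise} are at most $1/\delta$ and $2^{-R}/\delta$, respectively. By Markov's inequality, it fails to be good with probability at most $2K\delta$. In that case put $\tilde h=0$.

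In the good case, let $P_i$ be the tame part of the Fourier expansion of $F_i$, and define $\tilde h$ like $h$, with $P_i$ in place of $F_i$. We have $\|F_i-P_i\|_2\le(2^{-R}/\delta)^{1/2}$, and \eqref{eq:hyper} gives $\|P_i\|_{2K}\le\delta^{-1/2}$. For every fixed $c$, each argument $c+L_j(i+j)$ is uniform in $\cC$. Replacing the factors one at a time and applying H\"older's inequality, we obtain
\[
|h(c)-\tilde h(c)|\le K\,(2^{-R}/\delta)^{1/2}\,\delta^{-(K-1)/2}=K2^{-K^2}\le K\delta .
\]
This holds for all $c$, in particular for $c=\psi_j\circ\pi_j$. Hence replacing $h$ by $\tilde h$ changes \eqref{eq:theta} by at most $3K\delta$.

Let $\gamma(\lambda)$ be the absolute value of the Fourier coefficient of $\tilde h$ at $\lambda$, divided by $B$. By Lemma \ref{lem:spectral}, $\sum_\lambda\gamma(\lambda)\le1$. Define $\pi_j\lambda\in\cU^*$ by $(\pi_j\lambda)(\psi)=\lambda(\psi\circ\pi_j)$. Averaging over $\psi_j$ and using the Cauchy--Schwarz inequality, we get
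\begin{equation}\label{eq:cs}
|\Theta|\le3K\delta+B\Ex\sum_\lambda\gamma(\lambda)\,|\hat\phi(\pi_j\lambda)|\le3K\delta+B\sqrt p,\qquad\text{where}\quad p=\Ex\sum_\lambda\gamma(\lambda)\,\hat\phi(\pi_j\lambda)^2 .
\end{equation}

\paragraph{Decoding.}
The variable $\xi$ is independent of $(v_j,u_j)$, so the provers can use it as shared randomness. The first prover knows $(\xi,v_j)$ and samples $\lambda$ with probability $\gamma(\lambda)$. The second knows $(\xi,u_j)$ and samples $\mu\in\cU^*$ with probability $\hat\phi(\mu)^2$. With the remaining probabilities they answer arbitrarily. The event $\mu=\pi_j\lambda$ has probability $p$.

Since $\phi(\psi+1)=-\phi(\psi)$, a sampled $\mu$ has $\mu(1)=1$. So for each block $b$ the second prover can answer some $s_b\in\Gamma$ with $\mu(\one[\tau_b=s_b])=1$. The first prover answers a uniform element of $\supp_b\lambda$ in each block, or anything if this set is empty.

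If $\mu=\pi_j\lambda$, then an odd number of elements of $\supp_b\lambda$ project to $s_b$, and $|\supp_b\lambda|\le KR$ by Lemma \ref{lem:spectral}. Thus the provers win with probability at least $p\,(KR)^{-\kappa}$. Consequently,
\[
p\le(KR)^\kappa2^{-c_0\ell\kappa}\le2^{-\kappa}=(\delta/B)^2 .
\]
By \eqref{eq:cs}, $|\Theta|\le(3K+1)\delta\le2^{-K}$. This proves the lemma and Theorem \ref{thm:col}.
\end{proof}

\section{From colourings to clique covers}\label{sec:cover}

We now prove a general reduction from colouring to Boolean rank. It uses nothing about $H$ except its description.

\begin{theorem}\label{thm:total}
Let $H$ be a graph with an $(F,\Delta)$-description, let $m,D\ge1$ be integers, and put $\Xi=2^{\Delta+1}D$. In time polynomial in the input size, $m$ and $2^{\Xi^{O(1)}}$ one can construct a $0/1$ matrix $M$ such that
\begin{enumerate}
\item[(a)] $\brk(M)\le m\chi(H)+F+\Xi^{O(1)}$;
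\item[(b)] if $\alpha(H)\le2^{-13D}|V(H)|$, then $\brk(M)\ge m2^{D-1}$.
\end{enumerate}
\end{theorem}

\subsection{Grid certificates}

Apply Barrington's theorem \cite{barrington} to the negation of $\Psi$. It gives efficiently computable maps $\beta_1,\dots,\beta_W:\{0,1\}^{2\nu}\to S_5$, with $W=O(4^\Delta)$, such that each map depends on a single input bit and
\[
\beta_1(w)\cdots\beta_W(w)=1\iff\Psi(w)=1 .
\]
Write $P_l(w)=\beta_1(w)\cdots\beta_l(w)$, with $P_0(w)=1$.

Consider the grid with nodes $(a,l)$, where $0\le a\le D$ and $0\le l\le W$. Its edge set $E$ consists of the \emph{horizontal edges in column $l$}, directed from $(a,l-1)$ to $(a,l)$, and the \emph{vertical edges at level $a$}, directed from $(a-1,l)$ to $(a,l)$. The top side is $a=0$.

\begin{definition}\label{def:cert}
A \emph{certificate} for $w$ is a labelling $z:E\to S_5$ such that
\begin{enumerate}
\item[(i)] the top edge in column $l$ has label $\beta_l(w)$, and all other boundary edges have label $1$;
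\item[(ii)] in every unit square, the two directed paths of length two have equal products.
\end{enumerate}
\end{definition}

For $I\subseteq E$, let $\operatorname{col}(I)$ be the set of columns that contain a horizontal edge of $I$.

\begin{lemma}\label{lem:cert}
A string $w$ has a certificate if and only if $\Psi(w)=1$. Moreover, suppose that $\Psi(w)=\Psi(w')=1$, that $|I|<D$, and that $\beta_l(w)=\beta_l(w')$ for all $l\in\operatorname{col}(I)$. Then every certificate for $w$ agrees on $I$ with some certificate for $w'$.
\end{lemma}
\begin{proof}
Under (ii), all directed paths from $(0,0)$ to a node $o$ have the same product $\phi(o)$, and the edge from $o$ to $o'$ has label $\phi(o)^{-1}\phi(o')$. Conversely, labels of this form always satisfy (ii). Certificates therefore correspond to maps $\phi$ that equal $P_l(w)$ at each top node $(0,l)$ and equal $1$ on the other three sides. Such a map exists exactly when $P_W(w)=1$.

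For the second claim, let $\phi$ correspond to the given certificate. Choose a level $a^*\in[D]$ that contains no vertical edge of $I$. Put $\theta_l=P_l(w')P_l(w)^{-1}$, and define
\[
\phi'(a,l)=\theta_l\,\phi(a,l)\quad\text{for }a<a^*,\qquad \phi'(a,l)=\phi(a,l)\quad\text{for }a\ge a^* .
\]
Since $\theta_0=\theta_W=1$, the map $\phi'$ gives a certificate for $w'$. Vertical edges outside level $a^*$ keep their labels. For $l\in\operatorname{col}(I)$ we have $\theta_l=\theta_{l-1}$, so horizontal edges in column $l$ keep their labels too.
\end{proof}

\subsection{Construction}

Let $p=127$ and identify $S_5$ with a subset of $\F_p$. Let $Q=p^b$ be the least power of $p$ with $Q\ge(4p|E|)^4$, and put $\cX=\F_p^b\setminus\{0\}$. Note that $|E|$ and $Q$ are $\Xi^{O(1)}$. For $x,y\in\cX^E$, let $x*y\in\F_p^E$ be the vector of inner products $\langle x_e,y_e\rangle$.

Both the rows and the columns of $M$ are indexed by $V(H)\times[m]\times\cX^E$. The entry in row $(\omega,i,x)$ and column $(\omega',i',y)$ is \emph{important} if $(\omega,\omega')\in\cN$ and $x*y$ is a certificate for $(\eta(\omega),\eta(\omega'))$. Otherwise it is \emph{free}. All free entries equal $1$. An important entry equals $1$ if $(\omega,i)=(\omega',i')$, and equals $0$ otherwise.

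By Lemma \ref{lem:cert}, the two vertices of an important entry are equal or adjacent. The index $i$ creates $m$ copies of the colouring problem that share the cost of the free entries.

\subsection{Completeness}

\begin{proof}[Proof of Theorem \ref{thm:total}(a)]
The entries with $(\omega,\omega')\notin\cN$ are covered by $F$ rectangles of free entries. Every other free entry violates one of $O(|E|)$ conditions: that a given label lies in $S_5$, or an instance of (i) or (ii) in Definition \ref{def:cert}. Each condition depends on at most four pairs $(x_e,y_e)$ and at most one bit of a name. Fixing violating values of these defines a rectangle of free entries. So $O(|E|Q^8)=\Xi^{O(1)}$ further rectangles cover all the free entries.

Now take an optimal colouring of $H$. For each colour class $Z$ and each $i\in[m]$, consider the rectangle whose rows and columns are both $Z\times\{i\}\times\cX^E$. As $Z$ is independent, an important entry in it has $\omega=\omega'$ and hence equals $1$. These $m\chi(H)$ all-one rectangles cover all the important ones.
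\end{proof}

\subsection{Soundness}

Put $\theta=Q^{1/4}\ge4p|E|$. For $E'\subseteq E$, call a random $x\in\cX^E$ \emph{spread on $E'$} if for every $J\subseteq E'$ each value of $x_J$ has probability at most $(\theta/(Q-1))^{|J|}$. The following is a variant of a lemma from \cite{glmwz}.

\begin{lemma}\label{lem:spread}
If $x$ and $y$ are independent and spread on $E'$, then $(x*y)_{E'}$ takes every value in $\F_p^{E'}$ with positive probability.
\end{lemma}
\begin{proof}
Let $c\in\F_p^{E'}$ have support $J\neq\emptyset$. The matrix with entries $\exp\big(\frac{2\pi\mathrm i}p\sum_{e\in J}c_e\langle x_e,y_e\rangle\big)$, indexed by $x_J,y_J\in(\F_p^b)^J$, has orthogonal rows and operator norm $Q^{|J|/2}$. The probability vectors of $x_J$ and $y_J$ have squared Euclidean norm at most $(\theta/(Q-1))^{|J|}$. So the character $c$ of $(x*y)_{E'}$ has expectation of absolute value at most
\[
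\big(\sqrt Q\,\theta/(Q-1)\big)^{|J|}\le(2/\theta)^{|J|}.
\]
The sum of these bounds over all $c\ne0$ is at most $(1+2p/\theta)^{|E|}-1\le e^{1/2}-1<1$. The claim follows by Fourier inversion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:total}(b)]
For each vertex $\omega$ fix a certificate $z^\omega$ for $(\eta(\omega),\eta(\omega))$. Let $\mu_\omega$ be the uniform distribution on pairs $(x,y)$ with $x*y=z^\omega$. It is a product distribution over $e\in E$, and each $x_e$ and each $y_e$ is uniform in $\cX$.

Choose $\omega$ and $i$ uniformly and $(x,y)$ according to $\mu_\omega$. The entry in row $(\omega,i,x)$ and column $(\omega,i,y)$ is an important one. We show that any all-one rectangle $\mathcal R$ contains this entry with probability at most $2^{1-D}/m$, which proves (b).

Let $X_\omega$ be the set of $x$ such that $(\omega,i,x)$ is a row of $\mathcal R$ for some $i$. Define $Y_\omega$ in the same way for columns. For fixed $\omega$ and $(x,y)$ with $x*y=z^\omega$, the chosen entry lies in $\mathcal R$ for at most one value of $i$, since two values would put an important zero in $\mathcal R$. Hence it suffices to prove
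\begin{equation}\label{eq:goal}
\Ex_\omega\,\mu_\omega(X_\omega\times Y_\omega)\le2^{1-D}.
\end{equation}

Call $\omega$ \emph{heavy} if $\mu_\omega(X_\omega\times Y_\omega)\ge2^{-D}$. For heavy $\omega$, let $\mu'_\omega$ be $\mu_\omega$ conditioned on $X_\omega\times Y_\omega$. Choose a largest set $I\subseteq E$ for which there is a value $\xi$ with
\[
\mu'_\omega[(x,y)_I=\xi]\ \ge\ \theta^{|I|}\,\mu_\omega[(x,y)_I=\xi]\ >\ 0 .
\]
The empty set qualifies. Since $\mu'_\omega\le2^D\mu_\omega$, we have $\theta^{|I|}\le2^D$, and in particular $|I|<D$.

Let $\mu''_\omega$ be $\mu'_\omega$ conditioned on $(x,y)_I=\xi$. By the maximality of $I$, for every $J\subseteq E\setminus I$ the probability of a value of $(x,y)_J$ under $\mu''_\omega$ is at most $\theta^{|J|}$ times its probability under $\mu_\omega$. Summing over $y_J$, or over $x_J$, shows that both $x$ and $y$ are spread on $E\setminus I$ under $\mu''_\omega$.

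The \emph{type} of $\omega$ consists of $I$, $\xi$, and the at most $|I|$ bits of $\eta(\omega)$ that the maps $\beta_l$, $l\in\operatorname{col}(I)$, read on input $(\eta(\omega),\eta(\omega))$. Let $s_0$ be the largest integer with $\theta^{s_0}\le2^D$. The number of types is at most
\[
\sum_{s\le s_0}(2|E|Q^2)^s\le Q^{3s_0}\le2^{12D}.
\]

We claim that heavy vertices of the same type are non-adjacent. Suppose that $\omega$ and $\omega'$ are adjacent and share a type. Then $(\omega,\omega')\in\cN$, and the strings $w=(\eta(\omega),\eta(\omega))$ and $w'=(\eta(\omega),\eta(\omega'))$ both satisfy $\Psi$. By the definition of a type, $\beta_l(w)=\beta_l(w')$ for all $l\in\operatorname{col}(I)$. Lemma \ref{lem:cert} gives a certificate $z$ for $w'$ that agrees with $z^\omega$ on $I$.

Draw $x$ from the first marginal of $\mu''_\omega$ and, independently, $y$ from the second marginal of $\mu''_{\omega'}$. Then $x\in X_\omega$, $y\in Y_{\omega'}$ and $(x,y)_I=\xi$, so $x*y$ agrees with $z$ on $I$. By Lemma \ref{lem:spread}, with positive probability it agrees with $z$ outside $I$ as well. Thus $\mathcal R$ contains an important entry with $\omega\ne\omega'$. This entry is a zero, a contradiction.

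There are therefore at most $2^{12D}\alpha(H)\le2^{-D}|V(H)|$ heavy vertices. Every other vertex has $\mu_\omega(X_\omega\times Y_\omega)<2^{-D}$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{Budget}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K$ be the least power of two that is at least $c'\log g$, for a large constant $c'$. Construct $H$ by Theorem \ref{thm:col}. Apply Theorem \ref{thm:total} with $m=\lceil\log n\rceil$ and $D=\lfloor(K-1)/13\rfloor$, so that $\Xi=K^{O(1)}$. This gives a matrix $M$ in time $n^{K^{O(1)}}$.

If $\Phi$ is satisfiable, then $\brk(M)+2\le K^cm$ for an absolute constant $c$ that does not depend on $c'$. Set $k=K^cm$. If $\Phi$ is unsatisfiable, then $\alpha(H)\le2^{-13D}|V(H)|$, and so
\[
\brk(M)\ge m2^{D-1}\ge m2^{K/13-2}>gk ,
\]
provided that $c'$ is large enough.

Finally we use the standard passage to cliques \cite{orlin}. The vertices of $G$ are the rows and the columns of $M$. The rows form a clique, the columns form a clique, and a row is adjacent to a column when their entry is $1$. Cliques that meet both sides correspond to nonempty all-one rectangles. Hence $\brk(M)\le\ecc(G)\le\brk(M)+2$.
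\end{proof}

\section{Conclusions}

The double-exponential complexity of \ECC{} and of Boolean rank is not an artefact of asking for exact solutions. It persists for every constant ratio, and with an arbitrarily small loss in the power of $k$ it persists for ratio $2^{k^\varepsilon}$.

Two questions remain. First, our $\varepsilon$ is small, and we do not know whether ratio $2^{o(k)}$ is achievable in polynomial time. Second, the reduction is superpolynomial when the gap is not constant. It would be interesting to obtain Corollary \ref{cor:qp}, for polynomial-time algorithms, from $\mathrm P\ne\mathrm{NP}$ alone.

\end{document}
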